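\documentclass[11pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist{nosep}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\pre}{pre}
\DeclareMathOperator{\post}{post}

\title{Back-Linkages in Bidirected Graphs: a Polynomial Erd\H os--P\'osa Theorem for Alternating Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1965, Erd\H os and P\'osa proved that a graph without $k$ disjoint cycles has a feedback vertex set of bounded size. In 1996, Reed, Robertson, Seymour and Thomas proved the same for digraphs, confirming Younger's conjecture. Bidirected graphs generalise both settings: their cycles are the alternating cycles of a perfect matching in an arbitrary graph. Menger's Theorem fails for them, and to our knowledge it was open whether their cycles have the Erd\H os--P\'osa property.

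We prove that they do, with a polynomial bound: every bidirected graph has $k$ disjoint cycles or a set of $O(k^{50})$ vertices meeting all cycles. For fractional packings we obtain an almost linear bound.

The proof adapts the cycles of well-linked sets of Hatzel, Kreutzer, Milani and Muzi. We find a directed path of well-linked sets and close it by a back-linkage whose paths may return to the side on which they start.
\end{abstract}

\tableofcontents

\section{Introduction}

The theorem of Erd\H os and P\'osa~\cite{EP} says that every graph has $k$ disjoint cycles or $O(k\log k)$ vertices meeting all cycles, and this bound is tight. Its directed analogue, Younger's conjecture, was proved by Reed, Robertson, Seymour and Thomas~\cite{RRST} with a non-elementary bound. Hatzel, Kreutzer, Milani and Muzi~\cite{HKMM1,HKMM2} made the bound elementary, and a recent preprint of Campos, Ibiapina, Lopes, Nogueira and Sau~\cite{CILNS} gives a polynomial of degree about $2\cdot10^7$.

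In a \emph{bidirected graph}, each edge has a sign at each of its two distinct ends. A \emph{cycle} is a cycle of the underlying multigraph whose two edges at each vertex have opposite signs there. Split each vertex $v$ into an edge $v^+v^-$ and attach the original edges according to their signs. This gives a graph $G$ with a perfect matching $M$, and the cycles become the $M$-alternating cycles. Every pair $(G,M)$ arises in this way, and digraphs correspond to bipartite $G$. Because of this correspondence, Wiederrecht~\cite{W} proposed extending the structure theory of digraphs to bidirected graphs.

The basic obstacle is that Menger's Theorem fails even approximately. Bowler, Ghorbani, Gut, Jacobs and Reich~\cite{BMenger} found bidirected graphs with no two disjoint $X$-$Y$-paths and no small set meeting all of them. Positive results are known for $X$-paths~\cite{Nickel} and for rooted connectivity~\cite{ABJRT}. For cycles, the closest result is again due to Bowler et al.~\cite{BHit}: if $t$ vertices are needed to meet all cycles through a set $S$, then some family of disjoint cycles covers $t$ vertices of $S$. That family may consist of a single cycle. We know of no earlier bound, of any growth rate, in terms of the \emph{number} of disjoint cycles. Our main result gives a polynomial one.

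\begin{theorem}\label{thm:main}
Every bidirected graph has $k$ vertex-disjoint cycles or a set of $O(k^{50})$ vertices meeting all cycles.
\end{theorem}

The proof does not assume the directed case, so it also lowers the exponent of~\cite{CILNS} for digraphs.

Write $\nu(G,M)$ for the maximum number of disjoint $M$-alternating cycles and $\tau(G,M)$ for the minimum number of edges of $M$ meeting all of them. Let $\tau^*(G,M)$ be the common value of the two fractional relaxations. Our first step extends Seymour's theorem on fractional packings in digraphs~\cite{Sey}, with a slightly weaker bound.

\begin{theorem}\label{thm:frac}
For every $\varepsilon>0$ there is a constant $c$ such that $\tau(G,M)\le c\,\tau^*(G,M)^{1+\varepsilon}$ for every graph $G$ with a perfect matching $M$.
\end{theorem}

To pass to disjoint cycles we use the central idea of~\cite{HKMM2}: first build a long \emph{path of well-linked sets}, and then find a \emph{back-linkage} that avoids a stretch of it. Two changes are needed. First, a bidirected graph has no orientation, so we build the path inside an acyclic digraph obtained from a barrier. Second, we cannot prescribe which ends the back-linkage joins. We therefore allow it to join entries to entries and exits to exits. Such a back-linkage still yields many disjoint cycles, and its absence is certified by another barrier. Comparing these certificates for two different stretches gives a contradiction.

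Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:barriers} develops barriers. Theorem~\ref{thm:frac} is proved in Section~\ref{sec:frac}. Section~\ref{sec:paths} treats paths of well-linked sets, Section~\ref{sec:back} completes the proof of Theorem~\ref{thm:main}, and Section~\ref{sec:conclusion} poses two questions.

\subsection{Forcing numbers and properly coloured cycles}

The number $\tau(G,M)$ is the \emph{forcing number} of $M$, the least size of a subset of $M$ that lies in no other perfect matching. It equals $\nu(G,M)$ for planar bipartite graphs~\cite{PK}. By Theorem~\ref{thm:main}, the two are polynomially related in all graphs.

A cycle in an edge-coloured graph is \emph{properly coloured} if consecutive edges have different colours. The next bound is independent of the number of colours.

\begin{corollary}
Every edge-coloured graph has $k$ disjoint properly coloured cycles or a set of $O(k^{50})$ vertices meeting all of them.
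\end{corollary}
\begin{proof}
Replace each vertex $v$ by a matching edge $a_vb_v$ and one matching edge $v_iv_i'$ for each colour $i$. Join every $v_i'$ to $a_v$ and $b_v$. Replace each edge $uv$ of colour $i$ by $u_iv_i$. An alternating cycle that meets the gadget of $v$ crosses it exactly once, from some $v_i$ through $a_vb_v$ to some $v_j$ with $j\ne i$. Thus alternating cycles correspond to properly coloured cycles, and disjointness is preserved. Apply Theorem~\ref{thm:main}.
\end{proof}

Giving all edges different colours shows that the bound in Theorem~\ref{thm:main} must be $\Omega(k\log k)$.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Matchings.}
Throughout, $G$ is a finite simple graph with a perfect matching $M$. Parallel edges arising in the translation above can be discarded. An \emph{$M$-cycle} is an alternating cycle. An \emph{$M$-path} is an alternating path whose first and last edges are in $M$; it may be a single edge. For $Z\subseteq M$, we write $G[Z]$ for the subgraph induced by the ends of the edges in $Z$, and $G-Z$ for $G[M\setminus Z]$.

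Given $y\colon M\to\mathbb R_{\ge0}$, the \emph{weight} of a subgraph is the total weight of its edges in $M$. We call $y$ a \emph{fractional cover} if every $M$-cycle has weight at least $1$. The least total weight of a fractional cover is $\tau^*$. If $\tau^*>0$, then by duality there is a probability distribution on $M$-cycles that uses each vertex with probability at most $1/\tau^*$.

\begin{theorem}[Kotzig, see~\cite{LP}]\label{thm:kotzig}
If $G$ is non-empty and has no $M$-cycle, then some edge of $M$ is a bridge.
\end{theorem}

\paragraph{The Tutte matrix.}
Let $A$ be the skew-symmetric matrix on $V=V(G)$ with one indeterminate for each edge, and let $W=A^{-1}$. For $X,Y\subseteq V$ put $\rk(X,Y)=\rank W[X,Y]$. We use the following standard facts from linear algebra and matching theory~\cite{LP}.
\begin{itemize}
\item For $u\ne v$ we have $W_{uv}=\pm\Pf(A-u-v)/\Pf(A)$. This is non-zero exactly when an $M$-path joins $u$ and $v$.
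\item If $|X|=|Y|$, then $\det W[X,Y]=\pm\det A[V\setminus Y,V\setminus X]/\det A$. In particular, if $W[X,X]$ is non-singular, then $G-X$ has a perfect matching, so $X$ is the set of ends of a family of disjoint $M$-paths.
\item $\rk(X,Y)=\rank A[V\setminus Y,V\setminus X]+|X|+|Y|-|V|$.
\item For $U\subseteq V$ there is $S\subseteq U$ such that $G[U]-S$ has exactly $|S|+|U|-\rank A[U,U]$ odd components (Tutte--Berge).
\end{itemize}

\paragraph{Digraphs.}
A \emph{linkage} is a set of disjoint directed paths. In an acyclic digraph, $u\le v$ means that there is a directed path from $u$ to $v$. Every directed walk in such a digraph is a path.

\begin{theorem}[Seymour~\cite{Sey}]\label{thm:seymour}
Suppose a digraph has non-negative vertex weights of total at most $N$, where $N\ge1$, and every directed cycle has weight at least $1$. Then $O(N\log(4N)\log\log(4N))$ vertices meet all directed cycles.
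\end{theorem}

\section{Barriers}\label{sec:barriers}

Barriers describe the parts of $G$ that behave like a digraph.

\begin{definition}
A \emph{barrier} is a set $B\subseteq V(G)$ together with disjoint sets $K_b\subseteq V(G)\setminus B$, for $b\in B$, such that the edge $e_b\in M$ at $b$ has its other end in $K_b$, and all neighbours of $K_b$ outside $K_b$ lie in $B$. We call $K_b\cup\{b\}$ a \emph{cell}, $K_b$ its \emph{interior} and $e_b$ its \emph{stem}. A stem is traversed \emph{forwards} if it is traversed from $b$ into $K_b$.

The \emph{cell digraph} has vertex set $B$. It has one arc from $b$ to $b'$ for each alternating path (or cycle, if $b=b'$) that starts at $b$ with $e_b$, has all inner vertices in $K_b$, and ends at $b'$.
\end{definition}

The stem is the only edge of $M$ leaving an interior. This immediately gives the following.

\begin{observation}\leavevmode
\begin{enumerate}[label=\textup{(B\arabic*)}]
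\item\label{B1} Once an $M$-path traverses a stem forwards, it stays in cells, enters each of them by traversing its stem forwards, and ends in an interior. If an $M$-path leaves an interior by an edge other than the stem, then its next edge is a stem traversed forwards.
\item\label{B2} An $M$-cycle meeting a cell either lies in its interior or is a directed cycle of the cell digraph.
\item\label{B3} Every directed cycle of the cell digraph is an $M$-cycle. Every directed path, with its last stem appended, is an $M$-path lying in the cells of its vertices.
\end{enumerate}
\end{observation}

The next lemma is our substitute for Menger's Theorem. It is a form of the path-matching formula of Cunningham and Geelen~\cite{CG}; see also Frank and Szeg\H o~\cite{FS}. We prove the form we need.

\begin{lemma}\label{lem:rank}
For $X,Y\subseteq V(G)$ there is $Z\subseteq M$ with $|Z|\le\rk(X,Y)$ such that $G-Z$ has no $M$-path from $X$ to $Y$. Moreover, $G-Z$ has a barrier that contains all remaining vertices of $X\cap Y$ and whose interiors avoid $X\cup Y$.
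\end{lemma}
\begin{proof}
Enlarge $X$ and $Y$ as far as possible without increasing $r=\rk(X,Y)$, and put $U=V\setminus(X\cup Y)$. Consider an edge $ab$ with $a\notin Y$ and $b\notin X$. By maximality there is a vector $\alpha$ supported on $X$ such that $p=\alpha^{\mathsf T}W$ vanishes on $Y$ and $p_a\neq0$. Likewise there is $\beta$ supported on $Y$ such that $q=W\beta$ vanishes on $X$ and $q_b\ne0$.

Differentiate $\alpha^{\mathsf T}W\beta=0$ with respect to the indeterminate of $ab$. The terms involving the derivatives of $\alpha$ and $\beta$ vanish because of their supports. As $\partial W=-W(\partial A)W$, we obtain $p_bq_a=p_aq_b\ne0$. Hence $a,b\in U$.

It follows that there are no edges between any two of $X\setminus Y$, $Y\setminus X$ and $U$. It also follows that $A[V\setminus Y,V\setminus X]$ has the same rank as $A[U,U]$, so $|U|-\rank A[U,U]=|X\cap Y|-r$. Add $X\cap Y$ to a Tutte--Berge set of $G[U]$ to obtain a set $S$. Then $G-S$ has $|S|-r$ odd components inside $U$.

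For each of these components choose an edge of $M$ joining it to $S$. Let $Z$ consist of the edges of $M$ at the other $r$ vertices of $S$. What remains of $S$ and of the odd components is the required barrier. An $M$-path from $X$ to $Y$ in $G-Z$ would meet $S$. Before its first vertex in $S$ it lies in $X\setminus Y$, so at that vertex it traverses a stem forwards. By~\ref{B1} it ends in an interior, a contradiction.
\end{proof}

\begin{lemma}\label{lem:far}
Let $y\colon M\to\mathbb R_{\ge0}$ and $R>0$. If every $M$-path from $X$ to $Y$ has weight at least $R$, then $\rk(X,Y)\le2y(M)/R$.
\end{lemma}
\begin{proof}
Give the indeterminate of $e\in M$ the value $-y(e)$ and all other indeterminates the value $0$. The value of a monomial is the sum over its factors, and the value of a non-zero polynomial is the least value of its monomials. This extends to a valuation on rational functions, and $\Pf(A)$ has value $-y(M)$.

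For distinct $u\in X$ and $v\in Y$, every perfect matching of $G-u-v$ omits the $M$-edges of some $M$-path from $u$ to $v$. So all non-zero entries of $W[X,Y]$ have value at least $R$, and a non-zero minor of order $r$ has value at least $rR$. This minor is a non-zero polynomial divided by $\det A=\Pf(A)^2$, so its value is at most $2y(M)$.
\end{proof}

Without $M$-cycles, we can find a barrier that breaks the graph into light pieces.

\begin{lemma}\label{lem:acyclic}
Suppose $G$ has no $M$-cycle, and let $\eta>0$. Consider a family of $M$-paths with non-negative masses of total $\Lambda$. Let the mass of a vertex set be the total mass of the paths meeting it, and suppose each vertex has mass at most $\eta/4$. Then there are $Z\subseteq M$ with $|Z|\le\max(0,4\Lambda/\eta-2)$ and a barrier $B$ in $G-Z$ such that every component of $(G-Z)-B$ has mass at most $\eta$.
\end{lemma}
\begin{proof}
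We use induction on $|M|$. If $\Lambda\le\eta$, take $Z=B=\emptyset$. If $G$ is disconnected, treat its components separately. Otherwise Theorem~\ref{thm:kotzig} gives a bridge $uv\in M$. Let $G_u$ and $G_v$ be its sides. Their masses satisfy $\Lambda_u+\Lambda_v\le\Lambda+\eta/4$. Each path of the family meets $G_v-v$ in an $M$-path or not at all, and likewise for $G_u-u$, so induction applies to both graphs.

If one side, say $G_u$, has mass at most $\eta$, apply induction to $G_v-v$ and add $v$ to the barrier with interior $V(G_u)$. Otherwise apply induction to both graphs and add $uv$ to $Z$. Then $|Z|\le1+(4\Lambda_u/\eta-2)+(4\Lambda_v/\eta-2)\le4\Lambda/\eta-2$.
\end{proof}

\section{Fractional packings}\label{sec:frac}

As in~\cite{Sey}, we grow balls. The difficulty is that distances along $M$-paths do not obey the triangle inequality.

Fix a fractional cover $y$ and a \emph{root} $r\in V(G)$. Let $d(v)$ be the least weight of an $M$-path from $r$ to $v$, with $d(v)=\infty$ if there is none; in particular $d(r)=\infty$. The \emph{ball} $M_R$ consists of the edges of $M$ on $M$-paths of weight at most $R$ starting at $r$. Put
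\[
Y_R=\{v: d(v)>2R\},\qquad X_R=\{v\in Y_R: v\text{ is an end of an edge of }M_R\}.
\]

\begin{observation}\label{obs:oneway}
Every $M$-path $Q$ from $X_R$ to $Y_R$ has weight more than $R$.
\end{observation}
\begin{proof}
Some $M$-path from $r$ of weight at most $R$ meets $Q$. Follow it to its first vertex on $Q$, and continue along $Q$ through the $M$-edge at that vertex. This shows that one end $v$ of $Q$ has $d(v)\le R+y(Q)$. Both ends of $Q$ lie in $Y_R$.
\end{proof}

\begin{lemma}\label{lem:ball}
Let $R>0$ and suppose $y(e)\le R$ for all $e\in M$. Then there is $Z\subseteq M$ with $|Z|\le4y(M_{5R})/R$ such that every $M$-cycle of $G-Z$ meeting $M_R$ lies in $G[M_{5R}]$.
\end{lemma}
\begin{proof}
Call an edge of $M_R$ \emph{two-way} if it has no end in $X_R$. Let $H=G[M_{5R}\setminus M_R]$, and let $X'$ be the set of vertices of $H$ adjacent to an end of a two-way edge.

We claim that every $M$-path $Q$ in $H$ from $x\in X'$ to $v\in Y_{2R}$ has weight more than $R$. Suppose not, and let $uu'$ be a two-way edge with $u$ adjacent to $x$. Take lightest $M$-paths $P$ and $P'$ from $r$ to $u$ and to $u'$. Both have weight at most $2R$, and one has weight at most $R$. So the graph $P\cup P'\cup Q+ux$ has weight at most $4R$ and contains no $M$-path from $r$ to $v$.

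Apply Lemma~\ref{lem:rank} to this graph with the sets $\{r\}$ and $\{r,v\}$, whose rank is $0$. We obtain a barrier containing $r$ whose interiors avoid $v$. By~\ref{B1}, the edge $uu'$ lies in an interior whose stem is on both $P$ and $P'$, and hence in $M_R$. The $M$-path $u'uxQ$ does not use this stem, so by~\ref{B1} it ends in an interior. This contradiction proves the claim.

Now apply Lemmas~\ref{lem:rank} and~\ref{lem:far} to $X_R,Y_R$ in $G[M_{5R}]$ and to $X',Y_{2R}$ in $H$, restricting the sets to these graphs. Let $Z$ be the union of the two resulting sets. It has the required size.

Let $C$ be an $M$-cycle of $G-Z$ meeting $M_R$. Suppose that, moving along $C$, we finish an $M$-edge at a vertex $v$ with $d(v)\le4R$. Then the next $M$-edge lies in $M_{5R}$, because a lightest path to $v$ either contains it or can be extended by it.

If $C$ meets $X_R$, start there along the $M$-edge. Inductively we stay in $G[M_{5R}]$ and, by the choice of $Z$, finish every $M$-edge outside $Y_R$. Otherwise, every maximal subpath of $C$ in $G-M_R$ follows a two-way edge and so starts in $X'$. Inductively it stays in $H$ and finishes every $M$-edge outside $Y_{2R}$.
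\end{proof}

We also need Edmonds' weighted blossoms. Describing them by a threshold on edges follows Cygan, Gabow and Sankowski~\cite{CGS}.

\begin{lemma}\label{lem:blossom}
For every $\theta>0$ there is a family of disjoint vertex sets, called \emph{blossoms}, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every edge $uv$ with $d(u)+d(v)<\theta$ lies inside a blossom.
\item Exactly one edge $bb'\in M$ leaves each blossom $J$, say with $b'\in J$. Every $v\in J$ is joined to $b$ by an $M$-path in $J\cup\{b\}$ of weight at most $\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\gamma(e)=-y(e)$ for $e\in M$, and give the other edges tiny positive generic values $\gamma(e)$. The \emph{cost} of a matching $N$ is $y(M)+\gamma(N)$. If $d(v)<\infty$, let $N_v$ be the unique cheapest perfect matching of $G-r-v$, and let $d'(v)$ be its cost. Then $M\triangle N_v$ is an $M$-path from $r$ to $v$ of weight at most $d'(v)$, and $d'(v)$ is arbitrarily close to $d(v)$. Define $t(uv)=d'(u)+d'(v)+\gamma(uv)$. The blossoms are the vertex sets of the components formed by the edges with $t\le\theta$. This gives~(i).

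Let $t(uv)\le\theta$. By uniqueness, $N_u\triangle N_v$ contains no cycle, so together with $uv$ it forms an odd cycle $O$. For any edge $xx'$ of $O$, we can rematch inside $O$ to expose $x$ or $x'$. The two resulting matchings of $O$ and the edge $xx'$ partition $E(O)$, so $t(xx')\le t(uv)$. Thus $O$ lies inside the blossom $J$ of $uv$.

Consequently, all $N_v$ with $v\in J$ agree on the edges not inside $J$. Since $N_v$ exposes $v$, none of them has an edge leaving $J$. Choose $b'\in J$ with $d'(b')$ least. The path $M\triangle N_{b'}$ first enters $J$ by an edge of $M$, and by minimality it stops there. Hence this edge $bb'$ is the only edge of $M$ leaving $J$. Every path $M\triangle N_v$ with $v\in J$ enters through $bb'$ and stays in $J$. Finally, $d'(v)\le\theta$, because $d'(u)+\gamma(uv)\ge0$ for every edge $uv$ inside $J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frac}]
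Let $\xi=4^{-1/\varepsilon}$ and let $c$ be sufficiently large in terms of $\varepsilon$. We show that $\tau\le cN^{1+\varepsilon}$ whenever $y$ is a fractional cover of total weight $N$. Take a counterexample with $|M|$ least. Then $N\ge1$. Put $t=(cN^\varepsilon)^{1/2}$. Every $e\in M$ has $y(e)<t^{-2}$, since otherwise $\tau\le1+t^2(N-y(e))\le t^2N$.

We first show that
\begin{equation}\label{eq:giant}
y(M_{1/25})>(1-\xi)N\quad\text{for every root.}
\end{equation}
Suppose this fails for some root. Put $R_j=5^{-j-2}$ and $x_j=y(M_{R_j})/N$, and let $m$ be largest with $R_m\ge1/t$. For $j<m$, Lemma~\ref{lem:ball} and minimality, applied to $G[M_{R_j}]$ and $G-M_{R_{j+1}}$, give
\[
t^2N<\tau\le4t\,x_jN+t^2x_j^{1+\varepsilon}N+t^2(1-x_{j+1})N.
\]
That is, $x_{j+1}<x_j(4/t+x_j^\varepsilon)$. As $x_j\le1-\xi$ and $t\ge\sqrt c$, the factor in brackets is at most a constant below $1$ depending only on $\varepsilon$. Since $m\ge\log_5t-3$, after $m/2$ steps this factor is at most $t^{-a}$ for some $a=a(\varepsilon)>0$. For large $c$ it follows that $x_{m-1}\le t^{-2-2/\varepsilon}$.

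As $N\le t^{2/\varepsilon}$, the ball $M_{R_{m-1}}$ has total weight at most $t^{-2}\le R_m$. All paths defining this ball lie inside it, so it equals $M_{R_m}$. This contradicts $x_m<x_{m-1}$ and proves~\eqref{eq:giant}.

Fix any root. By Lemma~\ref{lem:ball}, after deleting $O(N)$ edges of $M$, every $M$-cycle meeting $M_{1/25}$ lies in $G[M_{1/5}]$. By Observation~\ref{obs:oneway} and Lemmas~\ref{lem:rank} and~\ref{lem:far}, after deleting $O(N)$ more there is a barrier containing what remains of $X_{1/5}$. Give each vertex of its cell digraph the weight of its cell. By~\ref{B2}, \ref{B3} and Theorem~\ref{thm:seymour}, deleting $O_\varepsilon(N^{1+\varepsilon})$ stems destroys all $M$-cycles through $X_{1/5}$.

Each surviving $M$-cycle either avoids $M_{1/25}$ or has $d\le2/5$ at all its vertices. In the second case it lies inside a blossom of $G$ for $\theta=9/10$. Let $J$ be such a blossom, with $b,b'$ as in Lemma~\ref{lem:blossom}. The ball of radius $1/25$ with root $b'$ has no edge inside $J$. Indeed, a path from $b'$ leaves $J$ through $b$, and its first return to $J$ could be closed by~(ii) to an $M$-cycle of weight less than $1$. By~\eqref{eq:giant}, $J-b'$ has weight less than $\xi N$, and so does $G-M_{1/25}$. Minimality now gives
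\[
\tau\le O_\varepsilon(N^{1+\varepsilon})+c(\xi N)^\varepsilon\cdot2N\le cN^{1+\varepsilon},
\]
since the implicit constant does not depend on $c$. This is a contradiction.
\end{proof}

\section{Paths of well-linked sets}\label{sec:paths}

This section concerns acyclic digraphs only.

\subsection{Order-preserving linkages}

\begin{definition}
A \emph{layered linkage} of width $w$ and length $\lambda$ consists of $w$ disjoint directed paths, the \emph{rows}, and disjoint subgraphs $S_1,\dots,S_\lambda$, the \emph{layers}. Each row meets the layers in this order, each in a non-empty subpath. Each layer contains a directed path from any row to any other row.
\end{definition}

Across $n$ consecutive layers, any $n$ rows can be linked to any $n$ rows. Indeed, a set of fewer than $n$ vertices misses a source row, a target row and a layer, so Menger's Theorem applies. Groups of $w$ layers thus play the role of the clusters in a path of well-linked sets~\cite{HKMM2}.

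We need to control which source is linked to which target. The idea of counting the bijections realised by a run of clusters is taken from~\cite{CILNS}, where it is combined with an argument of Babai~\cite{Babai}. The alternative between many leaves and a long path of degree-two vertices is familiar from~\cite{LS,CC}.

We define
\[
w(\kappa,n)=\kappa(\kappa+1)(4n+5),\qquad\lambda(\kappa,n)=2n+72\kappa^4w(\kappa,n).
\]

\begin{lemma}\label{lem:order}
Let $2\le\kappa\le n$, and let $\mathcal A,\mathcal B$ be sets of $n$ rows in a layered linkage of width $w=w(\kappa,n)$ and length $\lambda=\lambda(\kappa,n)$. Then $\mathcal A$ and $\mathcal B$ can be linearly ordered so that, for all $\kappa$-sets $\mathcal A'\subseteq\mathcal A$ and $\mathcal B'\subseteq\mathcal B$, there is an order-preserving linkage from the starts of $\mathcal A'$ to the ends of $\mathcal B'$.
\end{lemma}
\begin{proof}
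Delete everything outside the rows and layers. By subdividing and extending rows, give each row a vertex \emph{at time $t$} after $S_t$ and before $S_{t+1}$, for $0\le t\le\lambda$. Linkages over consecutive time intervals can then be concatenated.

A \emph{run} consists of $2\kappa$ consecutive layers between times $n$ and $\lambda-n$. Its graph $\Gamma$ has the rows as vertices. Two rows are adjacent if some layer of the run has a directed path from one to the other with no inner vertex on a row. This graph is connected.

\smallskip\noindent\textbf{Case 1:} For some run, $\Gamma$ has a path $\rho_{-2n},\dots,\rho_{2n}$ of vertices of degree two.

In each layer of the run take a path from $\rho_0$ to $\rho_{2n}$, and stop it when it first meets $\rho_{2n}$ or $\rho_{-2n}$. By symmetry, assume that $\kappa$ of these paths stop on $\rho_{2n}$. For $1\le a<b\le2n$, each of them has a subpath from $\rho_a$ to $\rho_b$ that meets only the rows $\rho_a,\dots,\rho_b$.

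Link $\mathcal A$ to $\rho_1,\dots,\rho_n$ in the first $n$ layers, and link $\rho_{n+1},\dots,\rho_{2n}$ to $\mathcal B$ in the last $n$ layers. Order $\mathcal A$ and $\mathcal B$ accordingly. Given $\mathcal A'$ and $\mathcal B'$, use each of the $\kappa$ layers to move one path to its target row, starting with the largest index.

\smallskip\noindent\textbf{Case 2:} No run is as in Case 1.

Then each $\Gamma$ has a subtree with at least $\kappa+1$ leaves. This is clear if a breadth-first search has a level with more than $\kappa$ vertices. Otherwise $\Gamma$ has a shortest path with $w/\kappa$ vertices. Split it into $\kappa+1$ parts of $4n+5$ vertices. Among the middle $4n+1$ vertices of each part, one has a neighbour off the path. These neighbours are distinct because the path is shortest, and they serve as leaves.

We show that every bijection $\mathcal A'\to\mathcal B'$ is realised by a linkage, so any orders will do. For a $\kappa$-set $\mathcal C$ of rows, let $\Pi_t(\mathcal C)$ be the set of bijections $\mathcal A'\to\mathcal C$ realised between times $0$ and $t$. Put $\pi_t=\max_{\mathcal C}|\Pi_t(\mathcal C)|$. Then $1\le\pi_t\le\kappa!$, and $|\Pi_{t'}(\mathcal C)|\ge\pi_t$ for all $\mathcal C$ and all $t'\ge t+\kappa$.

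Put $\eta=1/(6\kappa w)$. Since $(1+\eta)^{12\kappa^3w}>\kappa!$, there is $t$ with $n\le t\le\lambda/2-3\kappa$ and $\pi_{t+3\kappa}\le(1+\eta)\pi_t$. Write $\Pi=\Pi_{t+\kappa}$ and consider the run between times $t+\kappa$ and $t+3\kappa$.

A \emph{step} is a bijection $\sigma\colon\mathcal C\to\mathcal C'$ that replaces one row by a $\Gamma$-neighbour outside $\mathcal C$ and fixes the other rows. If it follows the direction of the path witnessing this adjacency, then $\sigma\Pi(\mathcal C)$ and $\Pi(\mathcal C')$ both lie in $\Pi_{t+3\kappa}(\mathcal C')$. Both have at least $\pi_t$ elements, so each has at most $\eta\pi_t$ elements outside the other. This conclusion is symmetric, so it holds for every step.

Choose $\kappa+1$ leaves of the subtree and let $\mathcal C$ consist of $\kappa$ of them. Using the spare leaf, every permutation $\sigma$ of $\mathcal C$ is a product of at most $2\kappa$ moves between leaves, and hence of at most $2\kappa w$ steps. So $|\sigma\Pi(\mathcal C)\cap\Pi(\mathcal C)|\ge\frac23|\Pi(\mathcal C)|$. The average of the left-hand side over all $\sigma$ is $|\Pi(\mathcal C)|^2/\kappa!$, and thus $|\Pi(\mathcal C)|\ge\frac23\kappa!$.

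It follows that for every $\mathcal C$, at least two thirds of all bijections $\mathcal A'\to\mathcal C$ are realised by time $\lambda/2$. Symmetrically, two thirds of all bijections $\mathcal C\to\mathcal B'$ are realised after time $\lambda/2$. By the pigeon-hole principle, every bijection $\mathcal A'\to\mathcal B'$ is a composition of one of each kind.
\end{proof}

\subsection{Obtaining a chain}

\begin{definition}
A \emph{chain} of width $w$ and length $L$ in an acyclic digraph consists of vertices $z_0<\dots<z_L$ and $w$ disjoint directed paths, the \emph{rows}, each meeting every set $I(j-1,j)$ for $1\le j\le L$. Here $I(a,b)=\{v: z_a<v\le z_b\}$.
\end{definition}

A directed path between two vertices of $I(a,b)$ stays in $I(a,b)$. If $b\le a'$, then $u<v$ for all $u\in I(a,b)$ and $v\in I(a',b')$. So $I(a,a+2\lambda)$ contains a layered linkage of width $w$ and length $\lambda$, with the layers $I(a+2j-2,a+2j)$.

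We now find a chain among paths that intersect often.

\begin{lemma}\label{lem:chain}
Consider a random, possibly empty, directed path in an acyclic digraph $D$. Suppose it contains each vertex with probability at most $p$, and two independent copies meet with probability at least $\alpha>0$. Put $\delta=\alpha/(13L)$ and $q=\delta^3/8$. If $wp\le q$, then $D$ has a chain of width $w$ and length $L$ such that the random path meets each $I(j-1,j)$ with probability more than $q$.
\end{lemma}
\begin{proof}
We measure sets of paths, pairs and triples by the given distribution and its powers. For each pair of paths that meet, fix a common vertex $x(P,Q)=x(Q,P)$. Let $E_0$ be the set of these pairs. Let $E_{i+1}$ consist of the pairs $(P,Q)\in E_i$ such that
\[
\{R:(Q,R)\in E_i,\ x(Q,R)>x(P,Q)\}
\]
has measure at least $\delta$, and the same holds with $P$ and $Q$ exchanged. For fixed $Q$, the paths $P$ violating the displayed condition have measure at most $\delta+p$, as one sees by considering the one with $x(P,Q)$ earliest. So each round removes measure at most $4\delta$, and $E_{2L+1}\neq\emptyset$.

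For $0\le j\le L$ we construct a path $Q_j$, a vertex $z_j$ and a set $\mathcal S_j$ of measure at least $\delta/2$ such that
\[
(Q_j,R)\in E_{2L-2j}\quad\text{and}\quad x(Q_j,R)>z_j\qquad\text{for all }R\in\mathcal S_j.
\]
For $j=0$, take any $(P,Q_0)\in E_{2L+1}$ and $z_0=x(P,Q_0)$; the definition of $E_{2L+1}$ supplies $\mathcal S_0$. Given $j<L$, define
\[
\pre(Q)=\{P\in\mathcal S_j:(P,Q)\in E_{2L-2j-1},\ x(P,Q)>x(Q_j,P)\}.
\]
If this set is non-empty, let $z(Q)$ be the last of the vertices $x(P,Q)$ with $P\in\pre(Q)$, and put
\[
\post(Q)=\{R:(Q,R)\in E_{2L-2j-2},\ x(Q,R)>z(Q)\}.
\]
The pairs $(P,Q)$ with $P\in\pre(Q)$ have measure at least $\delta^2/2$, and each $\post(Q)$ has measure at least $\delta$.

Call $(P,Q,R)$ a \emph{link} if $P\in\pre(Q)$ and $R\in\post(Q)$. For $R\in\post(Q)$, a \emph{bypass} of $(Q,R)$ is a link $(P,Q',R)$ with $P\in\pre(Q)$ and $x(Q',R)\le x(Q,R)$. Call $(Q,R)$ \emph{weak} if some set of paths of measure at most $q$ contains $P$ or $Q'$ for every bypass, and fix such a set.

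The links $(P,Q,R)$ with $(Q,R)$ weak have measure at most $2q$. Those with $P$ in the fixed set contribute at most $q$. For each of the others, the paths $Q'$ that form a link $(P,Q',R)$ with $x(Q',R)\le x(Q,R)$ have measure at most $q$. For given $P$ and $R$, the paths $Q$ with this property have measure at most $q$, by considering the one with $x(Q,R)$ latest.

Since $2q=(\delta^2/2)(\delta/2)$, there is $Q_{j+1}$ such that
\[
\mathcal S_{j+1}=\{R\in\post(Q_{j+1}):(Q_{j+1},R)\text{ is not weak}\}
\]
has measure at least $\delta/2$. Put $z_{j+1}=z(Q_{j+1})$. Every $P\in\pre(Q_{j+1})$ has $x(Q_j,P)\in I(j,j+1)$. The set $\pre(Q_{j+1})$ has measure more than $q$, as otherwise every pair $(Q_{j+1},R)$ would be weak. This gives the required probabilities.

It remains to find the rows. Let $Z$ be a set of fewer than $w$ vertices. The paths meeting $Z$ have measure at most $q$. We claim that for every $R\in\mathcal S_j$ avoiding $Z$, some path in $D-Z$ meets $I(0,1),\dots,I(j-1,j)$ and ends at $x(Q_j,R)$. This is trivial for $j=0$. For $R\in\mathcal S_{j+1}$, take a bypass $(P,Q',R)$ of $(Q_{j+1},R)$ with $P$ and $Q'$ avoiding $Z$. The path for $P$ ends in $I(j,j+1)$, and we extend it along $P$, $Q'$ and $R$. This proves the claim.

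Let $D'$ be the union of all paths from $I(0,1)$ to $I(L-1,L)$ that meet every $I(j-1,j)$. Some member of $\mathcal S_L$ avoids $Z$, so the claim and Menger's Theorem give $w$ disjoint paths in $D'$ from $I(0,1)$ to $I(L-1,L)$. On any of them, and for $j\ge2$, let $uv$ be the first arc with $v>z_{j-1}$. This arc lies on a path that meets $I(j-1,j)$, necessarily after $u$. Hence $v\le z_j$, that is, $v\in I(j-1,j)$.
\end{proof}

\section{Constructing a back-linkage}\label{sec:back}

\subsection{Strands}

Let $T\subseteq M$ meet all $M$-cycles, and let $B$ be a barrier in $G-T$. By~\ref{B3}, its cell digraph $D$ is acyclic. For $F\subseteq B$, let $V(F)$ be the union of the cells of the vertices in $F$.

By~\ref{B1}, an $M$-path in $G-T$ traverses some stems backwards and then some stems forwards. It therefore has an initial part ending with the last backward stem, a \emph{middle part} avoiding $B$, and a final part starting with the first forward stem. Any of these may be empty. The final part follows a directed path of $D$ and stays in the cells of its vertices, and so does the reversed initial part. We call these directed paths \emph{strands}. The middle part meets at most one cell.

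Applying this to the components of $C-T$, an $M$-cycle $C$ with at most $\ell$ edges in $T$ has at most $2\ell$ strands and at most $\ell$ middle parts.

The next lemma uses the alternative between sparse and dense intersections, as in~\cite{MMPRS}.

\begin{lemma}\label{lem:dense}
Suppose $0<\nu(G,M)<k$. Put $N=\tau^*(G,M)$ and $\ell=\lceil2\tau(G,M)/N\rceil$, and assume $N\ge512k\ell^2$. Then there are $T$ and $B$ as above and a random $M$-cycle with at most $\ell$ edges in $T$ such that each vertex is used with probability at most $4/N$, and two independent copies have intersecting strands with probability at least $1/(2k)$.
\end{lemma}
\begin{proof}
Let $T_0\subseteq M$ be a smallest set meeting all $M$-cycles. Take a random $M$-cycle $C$ using each vertex with probability at most $1/N$. Condition on $C$ having at most $\ell$ edges in $T_0$, an event of probability at least $1/2$ by Markov's inequality.

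Apply Lemma~\ref{lem:acyclic} in $G-T_0$ to the components of the graphs $C-T_0$, each with the probability of $C$ as its mass, and with $\eta=1/(32k\ell)$. We obtain $B$ and $Z$ with $|Z|\le128k\ell^2$. Put $T=T_0\cup Z$ and condition on $C$ avoiding $Z$, again an event of probability at least $1/2$. Now each vertex is used with probability at most $4/N$, and each component of $(G-T)-B$ is met with probability at most $2\eta$.

By the Motzkin--Straus Theorem~\cite{MS}, two independent, identically distributed vertices of a graph with independence number less than $k$ are equal or adjacent with probability at least $1/k$. So two copies of $C$ meet with probability at least $1/k$. They share an edge of $T$ with probability at most $4\ell/N$. One meets a middle part of the other with probability at most $4\ell\eta$. These two bounds sum to at most $1/(2k)$. Any other common vertex lies in the cell of some $b\in B$ that is on a strand of both cycles.
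\end{proof}

\subsection{Closing the cycles}

We define
\begin{gather*}
\kappa=4k,\qquad n=16k^3,\qquad w=w(\kappa,n),\qquad\lambda=\lambda(\kappa,n),\qquad s=4n,\\
g=\ell(4s+9),\qquad h=2k(2g+1),\qquad L=h(2\lambda+2)+3(h+1)(hs+1).
\end{gather*}
Observe that $w=O(k^5)$, $\lambda=O(k^9)$, $hs=O(k^7\ell)$ and $L=O(k^{13}\ell^2)$.

Suppose $D$ has a chain of width $w$ and length $L$. A \emph{station} is a set $F=I(a,b)$ with $0<a<b<L$, and its \emph{extension} is $F^+=I(a-1,b+1)$. It is \emph{long} if $b-a=2\lambda$ and \emph{short} if $b-a=1$. Inside $F^+$, every vertex of $F$ can be reached from every row and can reach every row.

Viewed in $G$, each row meets $V(F)$ in an $M$-path. We call the edges of the row just before and after this path its \emph{entry} and its \emph{exit}. A \emph{back-linkage} for $F$ is a set of disjoint alternating paths with both ends but no inner vertex in $V(F)$, whose end edges are entries or exits.

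\begin{lemma}\label{lem:close}
If a long station has a back-linkage using at least $2n$ entries and at least $2n$ exits, then $G$ has $k$ disjoint $M$-cycles.
\end{lemma}
\begin{proof}
A linkage through the layered linkage of $F$ gives disjoint $M$-paths inside $V(F)$ from entries to exits: use~\ref{B3}, and follow the target row through its last cell in $F$.

Suppose first that $n$ paths of the back-linkage join an exit to an entry. Order their entries and their exits by Lemma~\ref{lem:order}. By the Erd\H os--Szekeres Theorem, $4k$ of the paths induce an order-preserving or an order-reversing bijection. Together with an order-preserving linkage through $F$, they form at least $2k$ disjoint $M$-cycles. This is the closing argument of~\cite{RRST}.

Otherwise there are $(2k)^3$ paths joining two entries and $(2k)^3$ paths joining two exits. Order these $n$ entries and $n$ exits by Lemma~\ref{lem:order}. Among $(2k)^3$ disjoint pairs in an ordered set, there are $2k$ that are pairwise in series, pairwise nested or pairwise crossing (see~\cite{HJW}). Indeed, the Erd\H os--Szekeres Theorem gives $2k$ nested pairs or $(2k)^2$ pairs with no two nested, and Dilworth's Theorem settles the latter case.

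Choose such pairs on both sides, number their elements $0,\dots,4k-1$ in order, and link equal numbers through $F$. On each side the pairing is one of the involutions
\[
2i\leftrightarrow2i+1,\qquad i\leftrightarrow4k-1-i,\qquad i\leftrightarrow i+2k\pmod{4k}.
\]
These commute with each other. So each resulting $M$-cycle uses at most four of the $4k$ paths through $F$, and there are at least $k$ cycles.
\end{proof}

We now come to the main step of the proof.

\begin{lemma}\label{lem:back}
Suppose that for every $1\le j\le L$ and every $Z\subseteq M$ with $|Z|\le hs$, there is an $M$-cycle that avoids $Z$, has at most $\ell$ edges in $T$, and has a strand meeting $I(j-1,j)$. Then $G$ has $k$ disjoint $M$-cycles.
\end{lemma}
\begin{proof}
Assume it does not. Choose long stations $F_1<\dots<F_h$, and $hs+1$ short stations in each of the $h+1$ gaps before, between and after them, with all extensions disjoint.

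Obtain $G_i$ from $G-V(F_i)$ as follows. For each entry or exit of $F_i$, with end $o$ outside $V(F_i)$, add a path $ox'x$ on two new vertices and put $x'x$ in $M$. We call $x$ an entry or exit \emph{terminal}. Let $X$ and $Y$ be the sets of exit and entry terminals, respectively.

Suppose $\rk(X,X\cup Y)$ and $\rk(Y,X\cup Y)$ are both at least $s=4n$ in $G_i$. Then the skew-symmetric matrix $W[X\cup Y,X\cup Y]$ has a row basis with at least $2n$ elements in each of $X$ and $Y$. The principal submatrix on a row basis is non-singular. This gives a back-linkage as in Lemma~\ref{lem:close}, contrary to our assumption.

So one of the two ranks is less than $s$. We say $F_i$ has \emph{exit type} if the first is, and \emph{entry type} otherwise. Lemma~\ref{lem:rank} gives a set $Z_i$ of fewer than $s$ edges and a barrier $B_i$ in $G_i-Z_i$. We speak of its \emph{$i$-cells}, \emph{$i$-interiors} and \emph{$i$-stems}. If $F_i$ has exit type, then in $G_i-Z_i$:
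\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} every exit terminal is in $B_i$, and no terminal is in an $i$-interior;
\item\label{E2} no $M$-path joins an exit terminal to an entry terminal.
\end{enumerate}

We assume that at least $h/2$ long stations have exit type. The other case follows by reading rows, strands and paths of $D$ backwards, since a reversed $M$-path is an $M$-path.

Call a row \emph{$i$-clean} if it and its two terminals avoid $Z_i$. Call a station $F$ \emph{$i$-clean} if $V(F^+)$ avoids $Z_i$. At most $s$ rows and at most $s$ of the chosen stations are not $i$-clean. Each gap therefore has a short station that is $i$-clean for every $i$; we call it the \emph{probe} of that gap. Note also that $w\ge2s+2$.

For the next two claims, let $F_i$ have exit type and let $\rho,\rho'$ be distinct $i$-clean rows.

\begin{claim}\label{cl:stem}
If $F$ is an $i$-clean chosen station after $F_i$ and $x\in F$, then $e_x$ lies in an $i$-cell whose stem lies in $V(F^+)$.
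\end{claim}
\begin{proof}
Start at the exit terminal of $\rho$, follow $\rho$ into $F^+$, and continue inside $F^+$ to $x$, ending with $e_x$. Do the same for $\rho'$. By~\ref{E1} and~\ref{B1}, the edge $e_x$ lies in an $i$-cell and both $M$-paths contain its stem. The paths meet only in $V(F^+)$.
\end{proof}

Let $C$ be an $M$-cycle with at most $\ell$ edges in $T$. Call $i$ \emph{good} for $C$ if no middle part of $C$ meets $V(F_i)$, and every strand meeting $F_i$ meets at least $s+2$ of $F_1,\dots,F_h$ on each side of $F_i$. At most $\ell+2\ell\cdot2(s+2)=g$ indices are not good.

\begin{claim}\label{cl:avoid}
If $C$ avoids $Z_i$ and $i$ is good for $C$, then $C$ avoids $V(F_i)$.
\end{claim}
\begin{proof}
Let $\sigma$ be any strand of $C$ meeting $F_i$. It has vertices $x_1<x_2$ in two different $i$-clean stations after $F_i$. Go from the exit terminal of $\rho$ to $x_1$ as in Claim~\ref{cl:stem}, and then along $\sigma$ to $x_2$. This $M$-path traverses forwards the stem of the $i$-cell containing $e_{x_2}$. By Claim~\ref{cl:stem}, it does so after $x_1$. Hence
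\begin{equation}\label{eq:forward}
\text{every strand meeting $F_i$ traverses an $i$-stem forwards after $F_i$.}
\end{equation}

Suppose $C$ meets $V(F_i)$. Since $i$ is good, such a strand $\sigma$ exists. Start with the $i$-stem given by~\eqref{eq:forward} and follow $C$ in the direction of $\sigma$ until just before it next meets $V(F_i)$. Call this $M$-path $P$. By~\ref{B1}, it stays in $i$-cells and traverses $i$-stems only forwards. As $i$ is good, $P$ arrives at $V(F_i)$ along some strand $\sigma'$ meeting $F_i$. If it ran against the direction of $\sigma'$, then by~\eqref{eq:forward} it would traverse an $i$-stem backwards. So $P$ contains the part of $\sigma'$ before $F_i$, in the direction of $\sigma'$.

This part has vertices $u_1<u_2$ in two different $i$-clean stations $F'<F''$. By~\ref{E1} and~\ref{B1}, an $M$-path in $G_i-Z_i$ ending at an entry terminal traverses no $i$-stem forwards. The subpath of $\sigma'$ from $u_1$ to $u_2$ extends along $\rho$ to such a path, and it also lies on $P$. So it contains no $i$-stem, and $e_{u_1}$ and $e_{u_2}$ lie in the same $i$-interior $K$.

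Consider three $M$-paths to entry terminals: from $u_1$ via $\rho$, from $u_1$ via $\rho'$, and from $u_2$ via $\rho$. Each joins its row inside the extension of its starting station. By~\ref{B1}, all three leave $K$ through its stem. But the first two meet only in $V((F')^+)$, which the third avoids. This is a contradiction.
\end{proof}

Divide $k(2g+1)$ long stations of exit type into $k$ consecutive groups of size $2g+1$. For each group, use the hypothesis to choose an $M$-cycle that avoids all the sets $Z_i$ and has a strand meeting the probe directly after the group. Two of these $k$ cycles, $C$ and $C'$, intersect. Let $x<x'$ be vertices in which they meet their respective probes.

In the two corresponding groups choose indices $i<i'$ that are good for both cycles. Then $F_i<x<F_{i'}<x'$. By Claim~\ref{cl:avoid}, both cycles avoid $V(F_i)$ and $V(F_{i'})$.

Take a row $\rho$ that is both $i$-clean and $i'$-clean. Let $P$ start at its exit terminal in $G_i$ and follow $\rho$, making a detour through $x$ inside the extension of the first probe. Let it continue along $\rho$ through $F_{i'}$ into the extension of the second probe, and go from there to $x'$, ending with $e_{x'}$. By~\ref{B1}, this $M$-path follows a directed path in the cell digraph $D_i$ of $B_i$. Let $b,b'\in B_i$ be the vertices whose $i$-cells contain $x$ and $x'$. By Claim~\ref{cl:stem}, the vertex $b$ lies on $P$ before $V(F_{i'})$, and $b'$ lies on $P$ after $V(F_{i'})$.

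There is a directed walk in $D_i$ from $b'$ to $b$ whose arcs lie in $C\cup C'$. To see this, apply~\ref{B2}. If one of the cycles lies in an $i$-interior, then the other meets the $i$-cells of both $b$ and $b'$, and is a directed cycle through both. Otherwise both are directed cycles of $D_i$, and they have a common vertex in $D_i$.

Take a shortest walk in $D_i$ with arcs in $C\cup C'$ from a vertex of $P$ after $V(F_{i'})$ to a vertex of $P$ before $V(F_{i'})$. It has no inner vertex on $P$, so together with a subpath of $P$ it forms a directed cycle of $D_i$. By~\ref{B3} this is an $M$-cycle. It avoids $Z_{i'}$ and meets $V(F_{i'})$ exactly in the row $\rho$, using its entry and its exit. The rest of the cycle thus gives an $M$-path between the two terminals of $\rho$ in $G_{i'}-Z_{i'}$. This contradicts~\ref{E2}.
\end{proof}

\subsection{The Erd\H os--P\'osa theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
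Let $(G,M)$ correspond to the bidirected graph. We may assume $0<\nu(G,M)<k$. Put $N=\tau^*(G,M)$ and $\ell=\lceil2\tau(G,M)/N\rceil$. We claim that
\begin{equation}\label{eq:N}
N=O(k^{49}\ell^{13}).
\end{equation}
We may assume $N\ge512k\ell^2$ and apply Lemma~\ref{lem:dense}. Pad the list of strands of each cycle with empty paths to length $2\ell$, and pick a uniformly random member of the list of the random cycle. This random path in $D$ satisfies the assumptions of Lemma~\ref{lem:chain} with $p=4/N$ and $\alpha=1/(8k\ell^2)$. The corresponding value of $q$ satisfies
\[
1/q=8(13L/\alpha)^3=O(k^{42}\ell^{12}).
\]
Suppose that $(w+hs)p\le q$. Then Lemma~\ref{lem:chain} gives a chain of width $w$ and length $L$. For each $j$, the random cycle has a strand meeting $I(j-1,j)$ with probability more than $q$, while it meets any $hs$ given edges of $M$ with probability at most $q$. So Lemma~\ref{lem:back} gives $k$ disjoint $M$-cycles, a contradiction. Hence $N<4(w+hs)/q$, which proves~\eqref{eq:N}.

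Finally, apply Theorem~\ref{thm:frac} with $\varepsilon=1/700$. It gives $\ell=O(N^\varepsilon)$, so $N^{1-13\varepsilon}=O(k^{49})$ by~\eqref{eq:N}. Therefore
\[
\tau(G,M)=O\bigl(k^{49(1+\varepsilon)/(1-13\varepsilon)}\bigr)=O(k^{50}).\qedhere
\]
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have not optimised the exponent, and it is far from the lower bound $\Omega(k\log k)$. Our proof compares $\tau$ with $\tau^*$ and then $\tau^*$ with $\nu$, and each step suggests a question.

The loss in Theorem~\ref{thm:frac} arises because Lemma~\ref{lem:ball} multiplies the radius by a constant, whereas in digraphs an additive increase suffices.

\begin{question}
Is there a constant $c$ such that $\tau=O(\tau^*\log^c(\tau^*+2))$ for all graphs with a perfect matching?
\end{question}

Almost all of the exponent in Theorem~\ref{thm:main} comes from the second step, where we route all $k$ cycles through a single station. A much better bound may require finding cycles in many places at once.

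\begin{question}
Is $\tau(G,M)\le\nu(G,M)^{1+o(1)}$ when $G$ is not bipartite?
\end{question}

\end{document}
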